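# EISENSTEIN SERIES AND THE BANACH COHOMOLOGY OF AFFINE BUILDINGS

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Iwahori-Hecke algebra acts on Banach-valued functions on the chambers of a thick affine building. We sum the generating series of its Bernstein-Zelevinski elements in operator norm. If the Banach space is uniformly convex and the building is irreducible of dimension $n\ge2$, this series continues past the trivial character, and its regular part provides a contracting homotopy. It follows that a unimodular group acting properly and cocompactly on the building has no cohomology in degrees $0<k<n$, for any uniformly bounded representation on a super-reflexive space. The thickness may be small, and the building need not come from an algebraic group.

*2020 Mathematics Subject Classification.* 20C08, 20E42, 22E41, 46B20.

**Contents**

1. Notations and main result
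2. The cohomology of a module and the intertwining elements
3. Eisenstein series in a Banach module

## 1. Notations and main result

This note proves a vanishing theorem for the cohomology of affine buildings with uniformly convex coefficients. It settles the non-Archimedean case of the problem of vanishing below the rank for super-reflexive spaces, and it applies to exotic buildings as well.

Our formulas for the intertwining elements come from Opdam [16], whose method resembles part of ours. He assembles the Bernstein-Zelevinski elements into an Eisenstein series $\sum_x t(-x)\theta_x$, cuts it into geometric series over the dominant cone, and uses intertwining elements to continue it beyond its domain of convergence. In [16] the convergence is weak, and the outcome is a formula for the trace. We sum the same geometric series in operator norm, and the outcome is a contracting homotopy.

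Subsections 1.1 to 1.4 contain standard material, in the notation of [16]. All vector spaces are real.

### 1.1. The affine Weyl group

Let $R_0$ be a reduced irreducible root system with basis $\alpha_1,\dots,\alpha_n$. Let $W_0$ be its Weyl group, with simple reflections $S_0=\{s_1,\dots,s_n\}$ and longest element $w_0$. Let $X$ be the root lattice and $X^+$ the set of its dominant elements.

The group $W=W_0\ltimes X$ is a Coxeter group on $S=S_0\cup\{s_0\}$, and every irreducible affine Coxeter group is of this form. We write $l$ for the length and $t_x$ for the translation by $x$. The function $x\mapsto l(t_x)$ is additive on $X^+$. Proper subsets of $S$ generate finite groups, so:

(1.1) *if $x\ne0$, every $s\in S$ occurs in every reduced word for $t_x$.*

For $1\le i\le n$ we fix a positive multiple $x_i\in X^+$ of the $i$-th fundamental weight. It is fixed by all elements of $S_0$ other than $s_i$.

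### 1.2. The Iwahori-Hecke algebra

Let $q(s)>1$ ($s\in S$) be numbers which agree on conjugate generators, and extend $q$ multiplicatively along reduced words. The algebra $\mathcal H$ has a basis $T_w$ ($w\in W$), with $T_wT_{w'}=T_{ww'}$ when the lengths add, and $(T_s+1)(T_s-q(s))=0$. We shall mostly use
$$A_w=q(w)^{-1}T_w .$$

The trivial character $\chi$ is given by $\chi(A_w)=1$, and the Steinberg character by $\mathrm{St}(T_s)=-1$. For a left module $E$, let $E^\chi$ and $E^{\rm St}$ be the subspaces on which $\mathcal H$ acts by these characters.

For $J\subsetneq S$, let $e_J$ be the multiple of $\sum_{w\in W_J}T_w$ with $\chi(e_J)=1$. It is an idempotent, and $A_se_J=e_JA_s=e_J$ for $s\in J$.

### 1.3. The Bernstein-Zelevinski elements

Let $\delta$ be the character of $X$ with $\delta(x)=q(t_x)$ on $X^+$. It satisfies $\delta(\alpha_i)>1$ and $\delta(w_0x)=\delta(x)^{-1}$, by the product formula of [16, Definition 1.4].

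The map $x\mapsto A_{t_x}$ on $X^+$ extends to a homomorphism $x\mapsto A_x$ from $X$ to the units of $\mathcal H$. We have $\chi(A_x)=1$. The Bernstein-Zelevinski elements are $\theta_x=\delta(x)^{1/2}A_x$, and they span a commutative subalgebra $\mathcal A$. The following facts are due to Bernstein, Zelevinski and Lusztig ([15]; [16, Theorems 1.9 and 1.10]).

**Theorem 1.1.** *The elements $T_w\theta_x$ ($w\in W_0$, $x\in X$) form a basis of $\mathcal H$. For $s\in S_0$, the element $\theta_xT_s-T_s\theta_{s(x)}$ lies in $\mathcal A$, and it is zero if $s(x)=x$.*

### 1.4. The building and its cochains

Let $\mathfrak B$ be a building of type $W$ in which every $s$-panel lies in exactly $q(s)+1$ chambers, where $2\le q(s)<\infty$. Every thick, locally finite, irreducible affine building of dimension $n\ge2$ is of this kind [20]. The algebra $\mathcal H$ acts on functions on the set $\mathcal C$ of chambers: $A_wf(c)$ is the average of $f$ over the chambers at Weyl distance $w$ from $c$ [20].

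Let $G$ be a unimodular locally compact group, with Haar measure $\mu$, which acts on $\mathfrak B$ continuously, properly and preserving types. The trivial group is allowed. Let $\pi$ be an isometric representation of $G$ on a uniformly convex Banach space $V$, and let $1<p<\infty$. We denote by $E$ the Banach space of functions $f:\mathcal C\to V$ with $f(gc)=\pi(g)f(c)$ and
$$\|f\|^p=\sum_{c\in G\backslash\mathcal C}\mu(G_c)^{-1}\|f(c)\|^p<\infty. \tag{1.2}$$
We shall see in Lemma 3.2 that $E$ is stable under $\mathcal H$. The space $E^\chi$ consists of the constant functions in $E$. The space $E^{\rm St}$ consists of the *harmonic* ones, whose sum over the chambers of each panel is zero.

A function on the simplices of type $S\setminus J$ is the same as a function on $\mathcal C$ which is constant on $J$-residues. After ordering $S$, the complex of equivariant $p$-summable cochains is therefore
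$$C^k(E)=\bigoplus_{|J|=n-k}e_JE,\qquad (df)_J=\sum_{s\notin J}(-1)^{\#\{s'\notin J:\ s'<s\}}f_{J\cup\{s\}}. \tag{1.3}$$
Here $0\le k\le n$, and we give $C^k(E)$ the norm of the $\ell^p$-sum.

### 1.5. The main result

**Theorem 1.2.** *Let $n\ge2$. There are constants $K,\epsilon>0$, depending only on $W$, $q$, $p$ and the modulus of convexity of $V$, with the following properties.*

(1) *There is a projection $\Pi$ of $E$ onto $E^\chi$ such that*
$$\|A_w-\Pi\|\le Ke^{-\epsilon l(w)}\qquad(w\in W).$$

(2) *There are linear operators $\kappa:C^k(E)\to C^{k-1}(E)$ and $P:C^k(E)\to C^k(E)$, of norm at most $K$, such that*
$$d\kappa+\kappa d=1-P .$$
*We have $P=0$ for $0<k<n$. In degree $0$, $P$ is a projection onto the constant cochains. In degree $n$, it is the projection onto $E^{\rm St}$ along $dC^{n-1}(E)$.*

**Corollary 1.3.** *Let a unimodular locally compact group $G$ act continuously, properly and cocompactly on a thick, locally finite, irreducible affine building of dimension $n\ge2$. For every continuous, uniformly bounded representation of $G$ on a super-reflexive Banach space $V$, the continuous cohomology satisfies*
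$$H^k(G,V)=0\qquad(0<k<n).$$
*In particular, every continuous affine isometric action of $G$ on a uniformly convex space has a fixed point.*

This applies to all almost simple algebraic groups of rank $n\ge2$ over non-Archimedean local fields, and to their uniform lattices. It also applies to uniform lattices on exotic buildings of type $\tilde A_2$, $\tilde C_2$ or $\tilde G_2$.

**Remark 1.4.** For unitary coefficients and algebraic groups, the statement goes back to Garland [8] and Casselman [6]. In degree one, the super-reflexive case was conjectured for higher rank groups by Bader, Furman, Gelander and Monod [1]. Over non-Archimedean fields it was proved by Lafforgue [10] and Liao [12], who even allow spaces of nontrivial type.

For exotic buildings, Lécureux, de la Salle and Witzel [11] treat type $\tilde A_2$ in degree one, and Oppenheim [19] proves property (T) in all types. In higher degrees, Oppenheim [18] proves vanishing for certain classes of Banach spaces, provided the thickness is large in terms of the class.

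Vanishing below the rank for all super-reflexive spaces is proposed by Bader and Sauer [2], who obtain results in this direction for algebraic groups. To my knowledge it was open in the generality of Corollary 1.3, and so was the fixed point statement for exotic buildings of type $\tilde C_2$ and $\tilde G_2$.

**Corollary 1.5.** *Let $\mathfrak B$ be a finite product of buildings as in 1.4, trees being allowed, and let $N$ be its dimension. For $1<p<\infty$ we have $\ell^pH^k(\mathfrak B)=0$ when $k<N$. In degree $N$ the coboundaries are closed, and the harmonic cochains form a nonzero complement.*

**Remark 1.6.** This is the behaviour predicted by Gromov [9]. López Neumann proved vanishing in degree two for most groups of rank at least three [13], and non-vanishing in top degree [14]; see also [11] and [2]. I claim no priority for Corollary 1.5 in the case of Bruhat-Tits buildings.

**Corollary 1.7.** *In the situation of Theorem 1.2, every $f\in C^k(E)$ with $0<k<n$ satisfies*
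$$\|f-d\kappa f\|\le K\|df\| ,$$
*and every $f\in C^0(E)$ lies within distance $K\|df\|$ of a constant cochain. In particular, these inequalities hold with one constant on all finite quotients of $\mathfrak B$.*

**Example 1.8.** The hypotheses cannot be omitted.

- The Coxeter complex is not thick, and $W$ acts on Euclidean space without a fixed point.
- A minimal parabolic subgroup of a simple $p$-adic group acts properly and cocompactly on the building, but it is not unimodular. It has $H^1(G,\mathbf R)\ne0$.
- For $p=\infty$, the distance to a vertex defines a nonzero class in degree one.
- For $n=1$, let a cocompact free group act on $V=\ell^2(\mathbf Z)$ through a surjection onto $\mathbf Z$. There are almost invariant vectors but no invariant ones, so Theorem 1.2(1) fails.

## 2. The cohomology of a module and the intertwining elements

This section is algebraic, and $n\ge1$ is arbitrary. Formula (1.3) defines a complex $C^\bullet(E)$ for every left $\mathcal H$-module $E$. We study it by Casselman's method [6], [3, Chapter X], written in terms of $\mathcal H$ so that no admissibility is needed.

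### 2.1. The cochain complex of a module

The next lemma is well known; see [17].

**Lemma 2.1.** *There is a natural isomorphism $H^k(C^\bullet(E))\cong\operatorname{Ext}^k_{\mathcal H}(\chi,E)$.*

*Proof.* We have $C^k(E)=\operatorname{Hom}_{\mathcal H}(Q_k,E)$, where $Q_k=\bigoplus_{|J|=n-k}\mathcal He_J$ is projective. The differential of $Q_\bullet$ is the alternating sum of the maps $\mathcal He_J\to\mathcal He_{J'}$, $h\mapsto he_{J'}$, for $J\subset J'$.

The element $A_we_J$ depends only on the coset $wW_J$, and these elements form a basis of $\mathcal He_J$. Its image in $\mathcal He_{J'}$ is $A_we_{J'}$. So $Q_\bullet$, augmented by $\chi$, is the augmented chain complex of the Coxeter complex of $W$. That complex is contractible, hence $Q_\bullet$ is a resolution of $\chi$. □

### 2.2. Induced modules

For $I\subset S_0$, let $\mathcal H^I$ be the subalgebra generated by $\mathcal A$ and the $T_s$ with $s\in I$. By Theorem 1.1, $\mathcal H$ is a free right $\mathcal H^I$-module on the $T_w$, where $w$ runs over the shortest representatives of $W_0/W_I$. Put
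$$N_I=\mathcal H\otimes_{\mathcal H^I}\chi,\qquad N^j=\bigoplus_{|I|=j}N_I .$$
Thus $N^n=\chi$. The alternating sums of the natural surjections $N_I\to N_{I'}$ make $N^\bullet$ a complex.

**Lemma 2.2.** *There is an exact sequence of $\mathcal H$-modules*
$$0\to\mathrm{St}\to N^0\to N^1\to\dots\to N^{n-1}\to\chi\to0 .$$

*Proof.* The vector $A_w\otimes1\in N_I$ ($w\in W_0$) depends only on $wW_I$, and these vectors form a basis. Hence $N^\bullet$ is the augmented chain complex of the Coxeter complex of $W_0$, which is a sphere of dimension $n-1$. Its only homology is the line $L\subset N^0$ spanned by $\sum_{w\in W_0}(-1)^{l(w)}A_w\otimes1$.

It remains to find the character by which $\mathcal H$ acts on $L$. By Theorem 1.1,
$$\theta_xT_w\in T_w\theta_{w^{-1}x}+\sum_{u\in W_0,\ l(u)<l(w)}T_u\mathcal A .$$
Comparing coefficients of $T_{w_0}\otimes1$, we find that $\theta_x$ acts on $L$ by $\delta(w_0x)^{1/2}=\delta(x)^{-1/2}$. For $0\ne x\in X^+$, the element $T_{t_x}=\delta(x)^{1/2}\theta_x$ therefore acts by $1$. Each $T_s$ acts by $-1$ or by $q(s)>1$. By (1.1), all of them act by $-1$. □

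**Theorem 2.3.** *Suppose that $1-A_{x_i}$ is bijective on $E$ for $i=1,\dots,n$. Then $H^k(C^\bullet(E))=0$ for $k<n$, and*
$$E=C^n(E)=dC^{n-1}(E)\oplus E^{\rm St}.$$

*Proof.* Let $I\neq S_0$. Since $\mathcal H$ is free over $\mathcal H^I$, we have
$$\operatorname{Ext}^\bullet_{\mathcal H}(N_I,E)=\operatorname{Ext}^\bullet_{\mathcal H^I}(\chi,E).$$
Choose $i$ with $s_i\notin I$. By Theorem 1.1, $1-A_{x_i}$ is central in $\mathcal H^I$. Its actions on the right-hand side through the two arguments therefore agree. It is zero on $\chi$ and invertible on $E$, so these groups vanish.

By Lemma 2.2, the connecting homomorphisms now give natural isomorphisms
$$\operatorname{Ext}^{k-n}_{\mathcal H}(\mathrm{St},E)\cong\operatorname{Ext}^k_{\mathcal H}(\chi,E)\qquad(k\in\mathbf Z).$$
With Lemma 2.1 this proves the vanishing. For $k=n$ it gives a natural isomorphism $\partial_E:E^{\rm St}\to E/dC^{n-1}(E)$.

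The module $\mathrm{St}$ satisfies the hypothesis, because $\mathrm{St}(A_{x_i})=\pm q(t_{x_i})^{-1}$. Moreover $C^{n-1}(\mathrm{St})=0$. So $\partial_{\rm St}$ is multiplication by a scalar $b\ne0$. Naturality with respect to the maps $\mathrm{St}\to E$ shows that $\partial_E(v)$ is the class of $bv$. This proves the decomposition. □

### 2.3. A universal homotopy

Let $\Lambda$ be the algebra obtained from $\mathcal H$ by adjoining, universally, two-sided inverses of the $n$ elements $1-A_{x_i}$. The modules considered in Theorem 2.3 are exactly the $\Lambda$-modules.

**Corollary 2.4.** *There are an idempotent $P\in\Lambda$ and matrices $\kappa$ with entries in $\Lambda$ such that the following holds for every $\Lambda$-module $E$. On $C^k(E)$, the operator $d\kappa+\kappa d$ equals $1$ if $k<n$, and $1-P$ if $k=n$. The element $P$ projects $E$ onto $E^{\rm St}$ along $dC^{n-1}(E)$.*

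*Proof.* Apply Theorem 2.3 to the left module $\Lambda$. The complex $C^\bullet(\Lambda)$ consists of projective right $\Lambda$-modules, and
$$\Lambda=dC^{n-1}(\Lambda)\oplus\Lambda^{\rm St}$$
is a decomposition into right ideals. These are $(1-P)\Lambda$ and $P\Lambda$ for an idempotent $P$.

Replacing the last term of the complex by $(1-P)\Lambda$, we get a bounded exact complex of projective modules. It has a contracting homotopy, which we extend by zero on $P\Lambda$ and call $\kappa$. Since $C^\bullet(E)=C^\bullet(\Lambda)\otimes_\Lambda E$, the homotopy formula holds for all $E$.

Finally $PE\subset E^{\rm St}$ and $(1-P)E\subset dC^{n-1}(E)$. Both inclusions are equalities by Theorem 2.3. □

### 2.4. The intertwining elements

We quote the following from [16, Definition 2.4 and Theorem 2.8].

**Theorem 2.5.** *Let $\alpha$ be a simple root, and put $s=s_\alpha$ and $a=\delta(\alpha)^{1/2}$. There are $R_s\in\mathcal H$ and $j\in\{1,2\}$ such that:*

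(1) *$R_s\in(1-\theta_{-j\alpha})T_s+\mathcal A$ and $R_s\in T_s(1-\theta_{j\alpha})+\mathcal A$.*

(2) *$R_s\theta_x=\theta_{s(x)}R_s$ for all $x\in X$.*

(3) *$R_s^2=(a-\theta_\alpha)(a-\theta_{-\alpha})$ if $j=1$. If $j=2$, this expression is multiplied by $(u+\theta_\alpha)(u+\theta_{-\alpha})$ for a constant $u>0$.*

**Corollary 2.6.** *Put $c=a^{-2}$, so that $0<c<1$. Then*
$$(1-c)R_s=R_s(1-A_\alpha)-c\,(1-A_{-\alpha})R_s , \tag{2.1}$$
$$R_s^2=g_s\,(1-A_\alpha)\quad\text{with } g_s\in\mathcal A,\ \chi(g_s)>0. \tag{2.2}$$
*In particular $\chi(R_s)=0$.*

*Proof.* By (2) we have $R_sA_\alpha=cA_{-\alpha}R_s$, which is equivalent to (2.1). Formula (2.2) follows from (3), since $\theta_\alpha=aA_\alpha$ and $\chi(a-\theta_{-\alpha})=a-a^{-1}>0$. The last assertion follows by applying $\chi$ to (2.1). □

## 3. Eisenstein series in a Banach module

For $0\ne x\in X^+$ consider the series
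$$\mathcal E_x(\zeta)=\sum_{m\ge0}\zeta^mA_{mx}.$$
With $\zeta=\delta(x)^{1/2}t(-x)$, this is the part of Opdam's series $\sum_yt(-y)\theta_y$ that lies on the ray through $x$. If the $A_s$ act as contractions, it converges in norm for $|\zeta|<1$.

Corollary 2.4 asks for the values $\mathcal E_{x_i}(1)$, on the boundary of this domain. We shall see that, for $n\ge2$, the only obstruction is a simple pole coming from the invariant vectors.

### 3.1. Convex modules

**Definition 3.1.** *Let $\gamma:(0,2]\to(0,\infty)$ be a function. An $\mathcal H$-module $E$ which is a Banach space is called $\gamma$-convex if, for every $s\in S$, we have $\|A_s\|\le1$ and*
$$\|u\|\le1,\quad\|u\|-\|A_su\|<\gamma(\varepsilon)\quad\Longrightarrow\quad\|u-A_su\|\le\varepsilon .$$

In the terminology of Bruck and Reich [4], the $A_s$ are strongly nonexpansive. The next lemma is the only place in the proof of Theorem 1.2 where uniform convexity and unimodularity are used.

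**Lemma 3.2.** *The space $E$ of 1.4 is a $\gamma$-convex module, with $\gamma$ depending only on $q$, $p$ and the modulus of convexity of $V$.*

*Proof.* Fix $s$ and put $r=q(s)\ge2$. Choose representatives $\mathfrak p$ of the $G$-orbits of $s$-panels. By unimodularity, $\mu(G_c)$ depends only on the orbit of $c$. The $G_{\mathfrak p}$-orbit of a chamber $c\supset\mathfrak p$ has $\mu(G_{\mathfrak p})/\mu(G_c)$ elements. So (1.2) can be written
$$\|f\|^p=\sum_{\mathfrak p}\mu(G_{\mathfrak p})^{-1}\sum_{c\supset\mathfrak p}\|f(c)\|^p .$$
This embeds $E$ isometrically in a weighted $\ell^p$-sum $F$ of copies of $V$, indexed by the pairs $(\mathfrak p,c)$. By Day's theorem [7], $F$ has a modulus of convexity $\eta>0$ which depends only on $p$ and on that of $V$.

Let $\sigma$ be an isometry of $F$ which permutes the $r+1$ chambers of each $\mathfrak p$ cyclically. For $f\in E$ we have, in $F$,
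$$A_sf=r^{-1}(\sigma f+\sigma^2f+\dots+\sigma^rf).$$
Hence $A_s$ preserves $E$ and is a contraction.

Suppose that $\|f\|\le1$ and $\|f-A_sf\|>\varepsilon$. Then $\|f\|>\varepsilon/2$. Also $\|f-\sigma f\|>\varepsilon/r$, because $\|f-\sigma^jf\|\le j\|f-\sigma f\|$. Therefore
$$\|\sigma f+\sigma^2f\|\le2\bigl(1-\eta(\varepsilon/r)\bigr)\|f\| .$$
Estimating the other $r-2$ terms trivially, we get
$$\|f\|-\|A_sf\|\ge\tfrac2r\,\eta(\varepsilon/r)\|f\|\ge\tfrac\varepsilon r\,\eta(\varepsilon/r).$$
We take for $\gamma(\varepsilon)$ the minimum of the right-hand side over $s\in S$. □

We now fix $\gamma$. For $h\in\mathcal H$, let $\|h\|$ be the supremum of the operator norms of $h$ on all $\gamma$-convex modules. This is a submultiplicative seminorm with $\|A_w\|\le1$. The associated Banach algebra $\hat{\mathcal H}$ acts on every $\gamma$-convex module. All estimates in $\hat{\mathcal H}$ depend only on $W$, $q$ and $\gamma$.

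### 3.2. A first estimate

The following lemma is the usual argument for products of strongly nonexpansive maps [4], combined with the commutativity of $\mathcal A$. Hecke operators are used to study decay of matrix coefficients also by Caprace and Thom [5].

**Lemma 3.3.** *Let $0\ne x\in X^+$, and put $l=l(t_x)$.*

(1) *Let $u$ be a vector in a $\gamma$-convex module, with $\|u\|\le1$ and $\|u\|-\|A_xu\|<\gamma(\varepsilon)$. Then $\|u-A_su\|\le2l\varepsilon$ for all $s\in S$.*

(2) *If $h\in\mathcal A$ and $\chi(h)=0$, then $\|hA_x^m\|\to0$ as $m\to\infty$.*

*Proof.* (1) Let $t_x=r_l\cdots r_1$ be a reduced word. Put $u_0=u$ and $u_i=A_{r_i}u_{i-1}$. The norms $\|u_i\|$ do not increase, and their total loss is less than $\gamma(\varepsilon)$. So $\|u_i-u_{i-1}\|\le\varepsilon$ for every $i$, and
$$\|A_{r_i}u-u\|\le\|u-u_{i-1}\|+\|u_i-u\|\le2l\varepsilon .$$
By (1.1), every $s\in S$ is one of the $r_i$.

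(2) Write $h=\sum_wh_wA_w$, so that $\sum_wh_w=0$. Let $m>1/\gamma(\varepsilon)$, and let $v$ be a unit vector in a $\gamma$-convex module. The numbers $\|A_x^jv\|$ are non-increasing and lie in $[0,1]$. Hence $u=A_x^jv$ satisfies the hypothesis of (1) for some $j<m$.

It follows that $\|A_wu-u\|\le2l\,l(w)\varepsilon$ for all $w$. Since $h$ commutes with $A_x$,
$$\|hA_x^mv\|=\|A_x^{m-j}hu\|\le\Bigl\|\sum_wh_w(A_wu-u)\Bigr\|\le2l\varepsilon\sum_w|h_w|\,l(w).$$
This bound is independent of $v$ and of the module. □

### 3.3. Continuation of the series

Lemma 3.3 holds for trees too, and it gives no summable rate. When $n\ge2$, each intertwining element commutes with one of the $A_{x_k}$. This turns the estimate into exponential decay.

**Lemma 3.4.** *Let $\alpha=\alpha_i$ and $s=s_i$, and let $x=x_k$ with $k\ne i$. Then $\|R_sA_x^m\|$ and $\|(1-A_\alpha)A_x^m\|$ decay exponentially in $m$.*

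*Proof.* Since $s(x)=x$, the element $A_x$ commutes with $R_s$. Use the notation of Corollary 2.6, with $g=g_s$. By Lemma 3.3(2) we can choose $M\ge1$ such that $Z=A_x^M$ satisfies
$$\|(1-A_{\pm\alpha})Z\|\le\frac{1-c}4,\qquad\|(g-\chi(g))Z\|\le\frac{\chi(g)}2 .$$

Multiplying (2.1) by $Z^{m+1}$ gives
$$(1-c)R_sZ^{m+1}=(R_sZ^m)\bigl((1-A_\alpha)Z\bigr)-c\,\bigl((1-A_{-\alpha})Z\bigr)(R_sZ^m).$$
Hence $\|R_sZ^{m+1}\|\le\frac12\|R_sZ^m\|$, and so $\|R_sZ^m\|\le2^{-m}\|R_s\|$.

Next, (2.2) can be written
$$\chi(g)(1-A_\alpha)=R_s^2-(g-\chi(g))(1-A_\alpha).$$
Multiply this by $Z^{m+1}$, and put $b_m=\|(1-A_\alpha)Z^m\|$. We obtain
$$b_{m+1}\le2^{-m-1}\chi(g)^{-1}\|R_s\|^2+\tfrac12b_m .$$
Thus $b_m=O(m2^{-m})$. Since $\|A_x\|\le1$, both estimates extend from the powers of $Z$ to all powers of $A_x$. □

**Theorem 3.5.** *Let $n\ge2$. There is an idempotent $\Pi\in\hat{\mathcal H}$ with $\|\Pi\|\le1$ and $h\Pi=\Pi h=\chi(h)\Pi$ for all $h\in\mathcal H$, and there are $K,\epsilon>0$ such that*
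$$\|A_w-\Pi\|\le Ke^{-\epsilon l(w)}\qquad(w\in W). \tag{3.1}$$
*In particular, for $0\ne x\in X^+$, the power series*
$$\mathcal E_x(\zeta)-\frac{\Pi}{1-\zeta}=\sum_{m\ge0}\zeta^m(A_{mx}-\Pi)$$
*has radius of convergence greater than $1$.*

*Proof.* Put $y=x_1+\dots+x_n$. Then $A_y$ is the product of the commuting contractions $A_{x_k}$. For each $i$ there is a $k\ne i$. By Lemma 3.4, the norms of
$$(1-A_{\alpha_i})A_y^m,\qquad R_{s_i}A_y^m,\qquad A_y^mR_{s_i} \tag{3.2}$$
therefore decay exponentially.

The $\alpha_i$ generate $X$. So for every $x\in X$, the element $1-A_x$ lies in the ideal of $\mathcal A$ generated by the $1-A_{\alpha_i}$, and $\|(1-A_x)A_y^m\|$ decays exponentially. Taking $x=y$, we see that $A_y^m$ converges exponentially fast to an idempotent $\Pi$ of norm at most $1$. Taking $x$ arbitrary, we see that $h\Pi=\Pi h=\chi(h)\Pi$ for $h\in\mathcal A$.

Let $s=s_\alpha\in S_0$. By (3.2) we have $\Pi R_s=R_s\Pi=0$. Write $R_s=(1-\theta_{-j\alpha})T_s+b$ with $b\in\mathcal A$, as in Theorem 2.5(1). Then
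$$0=\Pi R_s-\chi(R_s)\Pi=(1-a^{-j})\bigl(\Pi T_s-\chi(T_s)\Pi\bigr).$$
So $\Pi T_s=\chi(T_s)\Pi$. The second expression for $R_s$ gives $T_s\Pi=\chi(T_s)\Pi$ in the same way. By Theorem 1.1, $h\Pi=\Pi h=\chi(h)\Pi$ for all $h\in\mathcal H$.

Now let $0\ne x\in X^+$. We have
$$1-\Pi=(1-A_y)\sum_{k\ge0}(A_y^k-\Pi),$$
and the sum converges. Lemma 3.3(2), with $h=1-A_y$, shows that $A_x^m-\Pi=A_x^m(1-\Pi)$ tends to $0$. For $m\ge1$ this element equals $(A_x-\Pi)^m$, so it tends to $0$ exponentially.

The monoid $X^+$ is generated by finitely many nonzero elements $y_j$. If $x=\sum_jm_jy_j$, then some $m_j$ is at least $l(t_x)/\sum_kl(t_{y_k})$. For this $j$ we have
$$A_x-\Pi=A_{x-m_jy_j}\bigl(A_{y_j}^{m_j}-\Pi\bigr).$$
This proves (3.1) for dominant translations.

Finally, any $w\in W$ lies in $W_0t_xW_0$ for some $x\in X^+$, and $l(t_x)\ge l(w)-2l(w_0)$. Multiplying an element $v\in W$ by $s\in S$ multiplies $A_v$ by $A_s$ or by $A_s^{-1}$, on the same side. Hence $A_w=hA_xh'$, where $h$ and $h'$ are products of at most $l(w_0)$ factors $A_s^{\pm1}$. There are finitely many such products, and $A_w-\Pi=h(A_x-\Pi)h'$. This proves (3.1). □

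### 3.4. Proof of the main theorem

By Lemma 3.2, $\hat{\mathcal H}$ acts on $E$. The image of $\Pi$ lies in $E^\chi$, and $\Pi=\lim A_y^m$ is the identity on $E^\chi$. So Theorem 1.2(1) follows from (3.1).

Decompose $E=E^\chi\oplus E'$, with $E'=\ker\Pi$. Both summands are submodules, and the two projections have norm at most $2$. We also have $E^{\rm St}\subset E'$, because $\Pi T_s=q(s)\Pi$.

On $E'$, the series $\mathcal E_{x_i}(1)$ converges by Theorem 3.5, and its sum is the inverse of $1-A_{x_i}$. Thus $E'$ is a $\Lambda$-module, and Corollary 2.4 provides $\kappa$ and $P$ on $C^\bullet(E')$. Their entries are fixed noncommutative polynomials in the $A_s$ and the $\mathcal E_{x_i}(1)$. Their norms are therefore bounded in terms of $W$, $q$, $p$ and $\gamma$.

The complex $C^\bullet(E^\chi)$ is the cochain complex of a single $n$-simplex with coefficients in $E^\chi$. Coning from a vertex gives a homotopy between the identity and a projection onto the constant $0$-cochains, with norms bounded in terms of $n$.

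Adding the two homotopies proves Theorem 1.2(2). □

### 3.5. Consequences for groups and for $\ell^p$-cohomology

*Proof of Corollary 1.3.* The type-preserving subgroup of $G$ is open and of finite index. It is again unimodular, and restriction to it is injective on cohomology. So we may assume that $G$ preserves types.

By [1, Proposition 2.3], a uniformly bounded group of operators on a super-reflexive space preserves an equivalent uniformly convex norm. We give $V$ such a norm and take $p=2$. Since the action is cocompact, $C^\bullet(E)$ is the complex of all equivariant cochains. The building is contractible and the stabilizers are compact and open, so this complex computes $H^\bullet(G,V)$ [3, Chapter X, §§1–2]. Now apply Theorem 1.2(2). The fixed point statement is the case $k=1$. □

*Proof of Corollary 1.5.* Let $E$ be the space of $\ell^p$-functions on the chambers of the product. The Hecke algebras of the factors act on $E$ and commute with each other. For each factor, $E$ is the module of 1.4 with $G$ trivial and $V$ an $\ell^p$-space, and $E^\chi=0$.

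For a factor of dimension at least two, the $1-A_{x_i}$ are invertible on $E$ by Theorem 3.5. For a tree, the chamber graph is non-amenable. This gives an inequality $\|f\|\le C\max_s\|f-A_sf\|$ on $E$, and Lemma 3.3(1) then gives $\|A_{x_1}\|<1$. So Corollary 2.4 applies to every factor, with bounded operators which commute with the Hecke algebras of the other factors.

The cellular $\ell^p$-cochain complex of the product is the total complex of the multicomplex obtained by applying (1.3) to each factor. Using the homotopies one after another, we contract it onto the image of the product of the commuting projections $P$. This image lies in degree $N$, and it is the space of harmonic cochains.

To see that it is nonzero, fix a chamber $c_0$ in a factor. Put $f(c)=(-1)^{l(w)}q(w)^{-1}$ when $c$ is at Weyl distance $w$ from $c_0$. This function is harmonic, and $\|f\|^p=\sum_wq(w)^{1-p}$ is finite because $W$ has polynomial growth. The product of these functions over all factors is a nonzero harmonic cochain. □

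*Proof of Corollary 1.7.* For $0<k<n$ we have $f-d\kappa f=\kappa df$. For $k=0$ we have $f-Pf=\kappa df$. □

After Lemma 3.3, the proof of Theorem 1.2 uses only the inequalities $\|A_s\|\le1$ and part (2) of that lemma. The theorem therefore extends to any class of Banach modules in which these two properties hold uniformly. I do not know whether nontrivial type of $V$ is enough on an exotic building. Real Lie groups and non-uniform lattices are not covered by Corollary 1.3.
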